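\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Glob}{Glob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\re}{Re}

\title{Integral geometry of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bernig, Fu and Solanes proved that the kinematic formulas of a complex space form, written in suitable bases, do not depend on the curvature. We prove this for every Riemannian homogeneous space $G/H$: its global kinematic formulas are those of the tangent space under $H$ and the translations. Neither isotropy nor unimodularity is assumed. Outside the isotropic case the formulas are necessarily infinite series, and the main work is to show that they sum to the kinematic integral for every pair of smooth polyhedra. We also extend the explicit formulas of complex projective space from isometries to all projective transformations.
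\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Kinematic formulas and curvature}
The principal kinematic formula of Blaschke, Santal\'o and Chern separates the variables in an integral over the euclidean group:
\[
\int\chi(A\cap gB)\,dg=\sum_{i+j=n}c_{ij}\,\mu_i(A)\mu_j(B).
\]
It gives the mean Euler characteristic of an intersection in terms of the intrinsic volumes of the two sets. Formulas of this shape hold in every \emph{isotropic} space, that is, whenever a group $G$ of isometries is transitive on the unit tangent bundle of $M$ \cite{fu90}. The $\mu_i$ are then replaced by a basis of the finite-dimensional algebra $\V^G(M)$ of invariant smooth valuations, and the coefficients define the kinematic operator $k:\V^G\to\V^G\otimes\V^G$.

Building on the flat case \cite{befu}, Bernig, Fu and Solanes \cite{bfs} computed the operator $k_\lambda$ of the complex space form of holomorphic curvature $4\lambda$. They found an algebra isomorphism $I_\lambda$ from the flat invariant valuations to the curved ones such that
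\begin{equation}\label{eq:bfs}
k_\lambda(\chi)=(F_\lambda\otimes F_\lambda)k_0(\chi),\qquad k_\lambda\circ J_\lambda=(J_\lambda\otimes J_\lambda)\circ k_0 .
\end{equation}
Here $F_\lambda=(1-\lambda s)I_\lambda$, $J_\lambda=(1-\lambda s)^2I_\lambda$, and $s$ is the Crofton valuation of complex hyperplanes \cite[Theorems 3.17, 3.19, Proposition 3.18]{bfs}. Another isomorphism was later derived from a Weyl principle for K\"ahler manifolds \cite{bfsw}. Solanes and Wannerer \cite{sw} treated the exceptional spheres and asked whether the algebras are isomorphic for all isotropic spaces.

\subsection{Spaces that are not isotropic}
Most homogeneous spaces are not isotropic. Examples are the symmetric spaces of higher rank, Lie groups acting on themselves, and $S^{2n+1}$ under $U(n+1)$. So are $\CP^{2m-1}$ under $Sp(m)$, $m\ge2$, and complex hyperbolic space under its simply transitive solvable group.

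For such spaces Brothers \cite{brothers} and Howard \cite{howard} expressed the mean volume of an intersection of submanifolds as a double integral, and Howard did the same for certain curvature integrals. The mean volumes have been organized into a ring \cite{bblm}. For translations of $\R^n$ the Euler characteristic is covered by translative integral geometry \cite{rz,schweil}. We know of no analogue of \eqref{eq:bfs} for a curved space that is not isotropic.

There are three obstacles. The algebra $\V^G$ has infinite dimension. The functional $\int\chi(\cdot\cap gB)\,dg$ is in general not a smooth valuation, so the argument of \cite[Theorem 2.21]{bfs} that derives kinematic formulas from the product does not apply. Finally, the kinematic integral can diverge for domains with $C^2$ boundary.

\subsection{Results of this paper}
\subsubsection{General homogeneous spaces}
Let $M$ be a connected Riemannian manifold of dimension $n\ge2$ and $G$ a closed transitive group of isometries. Let $H$ be the stabilizer of $o\in M$ and put $V=T_oM$. We write $\V(M)$ for the smooth valuations on $M$, $\PP(M)$ for the compact smooth submanifolds with corners, and $\Val$ for the smooth translation-invariant valuations on $V$.

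The flat coefficients are as follows. Let $\langle e,e'\rangle$ be the coefficient of the volume in the Alesker product $ee'$. This pairing on $\Val$ is nondegenerate \cite{ale04} and $O(V)$-invariant. The Casimir operator of $SO(V)$ has finite-dimensional eigenspaces in $\Val$ \cite{abs}, and the pairing is nondegenerate on the $H$-fixed part of each. Choose a basis of each such part. Denote the basis vectors by $e_i$, their eigenvalues by $c_i\ge0$, and the dual vectors by $e^i$. These data depend only on $H\subset O(V)$; the pairing is computed on each irreducible component in \cite{kw}. Put
\[
\ssum_i a_i:=\lim_{\eps\downarrow0}\sum_i\exp(-\eps c_i)\,a_i,
\]
where terms with equal $c_i$ are added first.

\begin{theorem}\label{thm:main}
There are a canonical algebra isomorphism $I:\Val^H\to\V^G(M)$ and a canonical invertible valuation $\vartheta\in\V(M)$ with the following property. Put $J=\vartheta I$. Then for all $A,B\in\PP(M)$ and all $\phi,\psi\in\V(M)$,
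\begin{equation}\label{eq:main}
\int_G(\phi\cdot g_*\psi)(A\cap gB)\,dg=\ssum_i(\phi\cdot Ie_i)(A)\,(\psi\cdot Je^i)(B).
\end{equation}
The integral converges absolutely.
\end{theorem}

For $M=V$ and $G=H\ltimes V$, both $I$ and $J$ are the identity. So the next statement is \eqref{eq:bfs} for an arbitrary homogeneous space.

\begin{corollary}\label{cor:main}
For every $e\in\Val^H$,
\[
\int_GJe(A\cap gB)\,dg=\ssum_iJ(ee_i)(A)\,Je^i(B).
\]
If $G$ is unimodular, then $\vartheta$ is invariant, and $F=\vartheta^{1/2}I$ satisfies
\[
\int_G\chi(A\cap gB)\,dg=\ssum_iFe_i(A)\,Fe^i(B).
\]
\end{corollary}

Sections \ref{sec:basics} and \ref{sec:IJ} contain the algebraic preparation. The map $J$ is given by the finite formula \eqref{eq:J}, and $\vartheta$ by the determinant of Proposition \ref{prop:det}. We do not claim that $I$ is the particular isomorphism $I_\lambda$ in a complex space form.

The heart of the paper is Section \ref{sec:global}, where \eqref{eq:main} is proved with no genericity assumption on $A$ and $B$. In Section \ref{sec:remarks} we show that its form cannot be simplified. A finite formula exists only in isotropic spaces, the summation method cannot be omitted, and smoothness cannot be weakened to positive reach.

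\subsubsection{Complex projective space}
In $\CP^n$, with $\lambda=1$, we can also drop the assumption that the motions are isometries, and the answer is explicit. Let $\mu^1_{kq}$ be the valuations of \cite[Definition 3.7]{bfs} and $\omega_m$ the volume of the unit $m$-ball. For $0\le p,q\le n$ put
\[
\eta_{pq}=\frac{m!\,\omega_m}{(2\pi)^m}\,s^{\min(p,q)}\mu^1_{m,0},\qquad m=|p-q|.
\]
Let $l_0,\dots,l_n$ be the list $0,1,\dots,n$ with the entries $n-p$ and $n-q$ both replaced by their mean. For $a\in GL_{n+1}(\C)$ let $x_0,\dots,x_n$ be the eigenvalues of $a^*a$, and put
\begin{equation}\label{eq:phi}
\varphi_{pq}(a)=\frac{1!\,2!\cdots n!\ \det(x_i^{l_j})}{\prod_{i<j}(x_j-x_i)(l_j-l_i)}.
\end{equation}
The quotient is extended by continuity in $x$ and $l$.

\begin{theorem}\label{thm:proj}
Give $U(n+1)$ its invariant probability measure. For $a\in GL_{n+1}(\C)$, $\phi\in\V(\CP^n)$ and $A,B\in\PP(\CP^n)$,
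\[
\iint_{U(n+1)^2}\phi(A\cap g_1ag_2B)\,dg_1\,dg_2=\sum_{p,q=0}^n\varphi_{pq}(a)\,(\phi\cdot\eta_{n-p,n-q})(A)\,\eta_{pq}(B).
\]
\end{theorem}

This determines the kinematic formula of every compactly supported, unitarily bi-invariant measure on the projective group. For $a=1$ all $\varphi_{pq}$ equal $1$, and we get the global formulas of \cite{bfs} in diagonal form. The proof is in Section \ref{sec:proj}.

\section{Basics}\label{sec:basics}

\subsection{Notation}
Let $\pi:S^*M\to M$ be the cosphere bundle, $\alpha$ its contact form and $N(A)$ the normal cycle of $A$. A pair $\Omega=(\omega,\varphi)\in\Omega^{n-1}(S^*M)\times\Omega^n(M)$ defines the valuation $\Glob\Omega(A)=\int_{N(A)}\omega+\int_A\varphi$. Forms are twisted by the orientation bundle where necessary. We put $(g^*\phi)(A)=\phi(gA)$ and $g_*=(g^{-1})^*$.

The measure $dg$ is the left Haar measure whose image under $g\mapsto go$ is the volume. The character $\Delta$ is defined by $\int f(g'g)\,dg'=\Delta(g)\int f$. The groups $H$ and $SO(V)$ carry probability measures. A small ball $U\subset V$ about $0$ is identified with its image under $\exp_o$, so that $H$ acts linearly on it.

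\subsection{Valuations on manifolds}
We use four known facts; see \cite{survey} for background and \cite[Section 2.1]{bfsw} for a summary of the first two.

\begin{enumerate}
\item[(V1)] \cite{bebr,alebe} Let $D$ be the Rumin differential. The map
\[
\Glob(\omega,\varphi)\mapsto(\zeta,\tau)=(\pi_*\omega,D\omega+\pi^*\varphi)
\]
identifies $\V(M)$ with the closed space of pairs in $C^\infty(M)\times\Omega^n(S^*M)$ satisfying $\alpha\wedge\tau=0$, $d\tau=0$, $\pi_*\tau=d\zeta$. The number $\zeta(x)$ is the value of the valuation on $\{x\}$.

\item[(V2)] \cite{alebe} The product is $(\zeta_1\zeta_2,\ \zeta_1\tau_2+\zeta_2\tau_1+\tau_1*\tau_2)$. The values of $\tau_1*\tau_2$ over a point $x\in M$ are a continuous bilinear function of the values of $\tau_1,\tau_2$ over $x$. There is also a product $\phi\cdot\Omega$, pointwise in the same sense, with $\Glob(\phi\cdot\Omega)=\phi\cdot\Glob\Omega$. Both products commute with diffeomorphisms.

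\item[(V3)] \cite{survey,alebe} Generalized valuations are the continuous functionals on compactly supported valuations $\theta$. They include $[B]:\theta\mapsto\theta(B)$, and $\phi\in\V(M)$ acts by $\theta\mapsto\int\phi\theta:=(\phi\theta)(M)$. They are described by pairs $(\zeta,\tau)$ with distribution coefficients, and are smooth when this pair is smooth.

\item[(V4)] \cite{fu16} Let $\Psi_p$ be a smooth family of diffeomorphisms such that $p\mapsto\Psi_p\xi$ is a submersion for each $\xi\in S^*M$. Let $dp$ be a smooth measure with compact support. Then $\nu=\int[\Psi_pB]\,dp$ is smooth, and $(\theta\nu)(A)=\int\theta(A\cap\Psi_pB)\,dp$.
\end{enumerate}

We need two small extensions of (V4). First, $[\Psi_pB]$ may be multiplied by a valuation $\psi_p$ depending smoothly on $p$; the last integrand then becomes $(\theta\psi_p)(A\cap\Psi_pB)$. This is clear for finite sums $\psi_p=\sum a_j(p)\psi_j$ and follows in general by continuity. Second, submersivity is needed only over a neighborhood of the support of $\theta$. Indeed, we may compose with a further family that is the identity near this support.

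Write $\phi|_x$ for the values of $(\zeta,\tau)$ over $x$, and let $\F_x$ be the $C^\infty$ closure of the set of all $\phi|_x$. By (V2) it is a commutative Fr\'echet algebra. On $V$, translations identify every $\F_x$ with $\F:=\F_0$. Thus $\V(U)$ is a closed subalgebra of $C^\infty(U,\F)$, and $\Val$ is a closed subalgebra of $\F$.

The dilations grade the algebra $\F$ by \emph{weight}. The part $\zeta$ has weight $0$. The part of $\tau$ with $k$ factors $dx_j$ has weight $k$, where $1\le k\le n$. On $\Val$ the weight is the degree. A diffeomorphism does not lower weights, and it acts on the component of lowest weight through its derivative.

\subsection{The Steiner point}
Let $\Omega_0$ be the translation-invariant pair of forms on $V$ that defines the Gauss curvature measure, so that $\Glob\Omega_0=\chi$. In orthonormal coordinates the Steiner point has components $X_j=\Glob(x_j\Omega_0)$. They are homogeneous of degree one and satisfy $X_j(A+v)=X_j(A)+v_j\chi(A)$. Hence
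\[
X_j|_x=x_j+S_j
\]
with constant elements $S_j\in\F$ of weight one. The derivation $\sum S_j\partial_j$ of $C^\infty(U,\F)$ is nilpotent. Its exponential
\[
T=\sum_{|\beta|\le n}\frac1{\beta!}S^\beta\partial^\beta
\]
is an algebra automorphism that commutes with $O(V)$. The following is a form of Alesker's description of the graded algebra associated with $\V(U)$ \cite{survey}.

\begin{proposition}\label{prop:T}
$T$ maps $C^\infty(U,\Val)$ onto $\V(U)$. If $u,u'\in C^\infty(U,\Val)$ and $u$ has compact support, then
\begin{equation}\label{eq:int}
\int Tu\cdot Tu'=\int_U\langle u(x),u'(x)\rangle\,dx.
\end{equation}
\end{proposition}

\begin{proof}
For $e\in\Val$ we have $T(x^\beta e)=X^\beta e\in\V(U)$. Polynomials are dense, so $T$ maps $C^\infty(U,\Val)$ into $\V(U)$.

Conversely, suppose that $\phi\in\V(U)$ has no component of weight less than $k$. Then its component $\phi_k$ of weight $k$ takes values in $\Val$. This is obvious for $k=0$. For $k\ge1$, the lowest parts of the three equations in (V1) say that each value of $\phi_k$, extended by translation, satisfies those equations. Now $\phi-T\phi_k$ has only weights greater than $k$, and surjectivity follows by induction.

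By (V2), the $n$-form on $U$ in the pair $\theta\cdot\Omega_0$ is $\ell(\theta|_x)\,dx$ for a fixed continuous functional $\ell$ on $\F$. Hence $\int\theta=\int\ell(\theta|_x)\,dx$ if $\theta$ has compact support. On $\Val$, the functional $\ell$ is the coefficient of the volume. For $\theta=T(uu')$ the terms with $\beta\ne0$ integrate to zero, which gives \eqref{eq:int}.
\end{proof}

We obtain an $O(V)$-equivariant algebra homomorphism
\[
\sigma:\V(U)\to\Val,\qquad\sigma(\phi)=(T^{-1}\phi)(0),
\]
with $\sigma(X_j)=0$.

\section{The maps $I$ and $J$}\label{sec:IJ}

Informally, $Je$ is the integral of the flat valuation $e$ over those positions of a set for which $X=0$, the condition being read in the algebra of valuations. This is modeled on the gauge fixing of Faddeev and Popov \cite{fp}.

\begin{lemma}\label{lem:J}
There are continuous linear maps $J_x:\Val\to\V(M)$, smooth in $x\in U$, such that
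\begin{equation}\label{eq:av}
\int_Gg^*(Tu)\,dg=\int_UJ_x\bigl(u(x)\bigr)\,dx,\qquad u\in C_c^\infty(U,\Val).
\end{equation}
If $e\in\Val^H$ has degree $k$, then $J_0e$ has only weights $\ge k$, and its component of weight $k$ at $o$ is $e$.
\end{lemma}

\begin{proof}
The value of the left side over $y\in M$ is
\[
\sum_\beta\frac1{\beta!}\int_Gg^*\bigl(S^\beta\,\partial^\beta u(gy)\bigr)\,dg,
\]
where $g^*:\F_{gy}\to\F_y$. The map $g\mapsto gy$ is a proper submersion. Integrating $g^*$ along its fibers, relative to $dx$, gives operators $L_{x,y}:\F\to\F_y$. They are smooth in $(x,y)$ and do not lower weights. Integration by parts now gives \eqref{eq:av} with
\begin{equation}\label{eq:J}
(J_xe)|_y=\sum_{|\beta|\le n}\frac{(-\partial_x)^\beta}{\beta!}L_{x,y}(S^\beta e).
\end{equation}
This is a valuation, being the limit of \eqref{eq:av} for $u=fe$ as $f$ tends to the Dirac mass at $x$. The last claim holds because $L_{0,o}$ is the average over $H$.
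\end{proof}

Put $J=J_0$ and $\vartheta=J\chi$. For $g\in G$, $h\in H$ and $\phi\in\V^G(M)$, equation \eqref{eq:av} gives
\begin{equation}\label{eq:props}
g^*Je=\Delta(g)Je,\qquad J(h^*e)=Je,\qquad\phi\cdot Je=J(\sigma(\phi)e).
\end{equation}
For the last relation use $\phi\cdot g^*Tu=g^*T(T^{-1}\phi\cdot u)$. In particular $\vartheta(\{go\})=\Delta(g)>0$. The valuations that vanish on points form a nilpotent ideal with quotient $C^\infty(M)$, so $\vartheta$ is invertible.

\begin{proposition}\label{prop:I}
The map $I=\vartheta^{-1}J:\Val^H\to\V^G(M)$ is an algebra isomorphism with inverse $\sigma$.
\end{proposition}

\begin{proof}
By \eqref{eq:props}, $Ie$ is invariant. By equivariance, $\sigma$ maps $\V^G$ to $\Val^H$. A nonzero $\phi\in\V^G$ has the same lowest weight at all points, and its lowest component at $o$ is also that of $\sigma(\phi)$. So $\sigma$ is injective on $\V^G$. By Lemma \ref{lem:J}, $\sigma I-\mathrm{id}$ raises degrees, so $\sigma$ is surjective. Finally, the last relation of \eqref{eq:props} with $e=\chi$ reads $I\sigma(\phi)=\phi$.
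\end{proof}

The next statement replaces the factor $(1-\lambda s)^2$ of \eqref{eq:bfs}. It determines $\vartheta$, because the proof of injectivity applies equally to valuations that transform by $\Delta$.

\begin{proposition}\label{prop:det}
Let $Z_1,\dots,Z_n$ be Killing fields of $G$ with $Z_j(o)=\partial_j$. Then
\[
\sigma(\vartheta)=\det\bigl(\sigma(\mathcal L_{Z_j}X_i)\bigr)^{-1}.
\]
\end{proposition}

\begin{proof}
For small $v\in\R^n$ put $g_v=\exp\sum v_jZ_j$ and $Y(v)=\sigma(g_v^*X)\in\Val^n$. This is the sum of $g_vo\in U$ and a nilpotent vector. Hence $f(Y)$ is defined by a finite Taylor expansion for any function or distribution $f$ on $U$. For smooth $f$ we have $\sigma(g_v^*Tf)=f(Y(v))$: this holds for polynomials, and both sides depend on a finite jet of $f$.

Near $H$ write $g=hg_v$, so that $dg=j(v)\,dh\,dv$ with $j(0)=1$. Letting a radial $f$ tend to the Dirac mass $\delta$ gives $\sigma(\vartheta)=\int\delta(Y)\,j\,dv$. Since $Y(0)=0$, we may write $Y(v)=P(v)v$. Here $P(0)$ is the matrix in the statement, which is unipotent. From $Y_i\,\delta(Y)=0$ we get $v_i\,\delta(Y)=0$, and so $\delta(Y)=\sigma(\vartheta)\,\delta$.

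For $f$ supported near $0$ we also have $\int f(Y)\,dY_1\wedge\dots\wedge dY_n=\int f$. Indeed, by Stokes' theorem the left side is unchanged when the nilpotent part of $Y$ is scaled to zero. Letting $f\to\delta$ gives $\sigma(\vartheta)\det P(0)=1$.
\end{proof}

\section{Global kinematic formulas for homogeneous spaces}\label{sec:global}

\subsection{Convergence of the kinematic integral}
The normal cycle of an intersection is hard to control near tangencies. In an isotropic space the average over $H$ removes this difficulty. In general we use Yomdin's volume estimate instead.

\begin{lemma}\label{lem:yomdin}
Let $w:[0,1]^d\to\R^n$ be smooth and $0<r\le2$. The graph of $w/r$ over $\{|w|\le r\}$ has $d$-volume at most $Cr^{-1/2}$, where $C$ depends only on $d$, $n$ and $\|w\|_{C^{2d}}$.
\end{lemma}

\begin{proof}
Yomdin's estimate \cite{yomdin,gromov} says that if $u:[0,1]^d\to\R^n$ has $\|D^ku\|\le1$, then its graph over $\{|u|\le1\}$ has volume at most $C(d,n,k)$. Take $k=2d$ and divide the cube into $O(r^{-1/2})$ cubes of side $cr^{1/k}$. Apply the estimate to $w/r$ on each of them, rescaled to unit size.
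\end{proof}

\begin{proposition}\label{prop:holder}
Let $A,B\in\PP(M)$. Let $\Psi_q$ be a smooth family of diffeomorphisms, with $q$ in a compact cube, and let $\theta_{q,g}$ be a smooth family of valuations. Then
\[
\int_G\theta_{q,g}(\Psi_qA\cap gB)\,dg
\]
converges absolutely and is H\"older continuous in $q$ with exponent $a=1/(2n+1)$. The integral of the absolute value and the H\"older constant are bounded by a continuous seminorm of the family $\theta$.
\end{proposition}

\begin{proof}
Only a compact set of $g$ contributes. Multiplying $\theta_{q,g}$ by a fixed pair of forms for $\chi$, we obtain pairs $(\omega,\varphi)$ that represent it and depend smoothly on $(q,g)$. The bounds below involve only their $C^1$ norms.

By Sard's theorem $A_q=\Psi_qA$ and $gB$ are transverse for almost every $g$. The normal cycle of the intersection then has three parts \cite{fu90,fu16}: the part of $N(A_q)$ over $gB$, the part of $gN(B)$ over $A_q$, and the arcs joining a normal of $A_q$ to a normal of $gB$ at a common point. The first two parts, and the term with $\varphi$, give integrals of smooth forms over $H$-bundles with bases $N(A)\times B$, $A\times N(B)$ and $A\times B$. These are Lipschitz in $q$.

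For the third part, identify covectors with unit vectors and put
\[
E_q=\{(\xi,\xi',g)\in N(A_q)\times N(B)\times G:\ \pi\xi=g\pi\xi'\},\qquad w=\xi+g\xi'.
\]
This is an $H$-bundle over $N(A_q)\times N(B)$. Locally in $q$ it is parametrized by finitely many cubes, smoothly in $q$. Where $w\neq0$, the arc from $\xi$ to $g\xi'$ has midpoint $w/|w|$. Each half has length at most $\pi/2$. So it is parametrized over $[0,1]$ by a function $z$ of $\xi$, $g\xi'$ and $w/|w|$ with bounded derivatives. Up to sign, each half contributes
\begin{equation}\label{eq:join}
\int_{\{w\ne0\}\times[0,1]}z^*\omega\wedge dg.
\end{equation}

We claim that the form $dg$ is $O(|w|)$ on $E_q$. Along a curve in $E_q$ put $x=\pi\xi$ and $y=\pi\xi'$. Then $\dot x=\dot gy+g\dot y$, and the Legendrian conditions give $\xi\cdot\dot x=0=\xi'\cdot\dot y$. Therefore
\[
\xi\cdot\dot gy=-w\cdot g\dot y .
\]
By transitivity the covector $\dot g\mapsto\xi\cdot\dot gy$ on $G$ has norm bounded below. Hence $dg$ is its wedge product with a bounded form, and the claim follows.

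On $\{r/2\le|w|\le r\}$, the vector $w/|w|$ is a uniformly Lipschitz function of $w/r$. By Lemma \ref{lem:yomdin} and the claim, the integral over this set of the absolute value of the integrand in \eqref{eq:join} is at most $Cr\cdot r^{-1/2}$. Summing over dyadic scales proves absolute convergence, and shows that $\{|w|\le r\}$ contributes $O(r^{1/2})$.

Now cut off the integrand by a smooth function of $w/r$ that vanishes for $|w|\le r/2$ and equals $1$ for $|w|\ge r$. The resulting integral has $q$-derivative $O(r^{-n})$. So the values of \eqref{eq:join} at $q$ and $q'$ differ by at most $C(r^{1/2}+r^{-n}|q-q'|)$. Take $r=|q-q'|^{2a}$.
\end{proof}

\subsection{Smoothing by rotations}
Let $\kappa_\eps$, $0<\eps\le1$, be the heat kernel of $SO(V)$, and put $d=\dim SO(V)$. It satisfies the standard bounds
\begin{equation}\label{eq:heat}
|\nabla^j\kappa_\eps(\rho)|\le C_j\,\eps^{-(d+j)/2}\exp\bigl(-\operatorname{dist}(\rho,1)^2/C\eps\bigr).
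\end{equation}
The operator $R_\eps=\int\kappa_\eps(\rho)\,\rho^*\,d\rho$ acts on valuations and generalized valuations on $U$. It is self-adjoint and commutes with $O(V)$, and $R_\eps e^i=\exp(-\eps c_i)e^i$.

Choose $g_x\in G$, smooth in $x\in U$, with $g_xo=x$ and $g_0=1$. For a valuation or a pair of forms $\Omega$ put
\[
\widetilde\Omega(x)=(g_x^*\Omega)|_o.
\]
This is a section of a fixed vector bundle over the sphere $S_o^*M$. In this trivialization a $G$-invariant distribution is independent of $x$. The next lemma says that smoothing such a distribution causes no further loss under differentiation in $x$.

\begin{lemma}\label{lem:smooth}
If $U$ is small enough, then $\nu_\eps=R_\eps\mu$ is smooth on $U$ for every $G$-invariant generalized valuation $\mu$. For each $k$ there is $b$ such that for all multi-indices $\gamma$,
\[
\|\partial_x^\gamma\widetilde\nu_\eps(x)\|_{C^k(S_o^*M)}\le C_\gamma\,\eps^{-b}.
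\]
\end{lemma}

\begin{proof}
The part $\zeta$ of $\mu$ is constant. The part $\tau$ is given by a distribution $\tau_o$ on $S^*_oM$, of some finite order $k_0$. The local diffeomorphism $\Psi_{x,\rho}=g_{\rho x}^{-1}\,\rho\,g_x$ fixes $o$, and the part $\tau$ of $\widetilde\nu_\eps(x)$ is
\begin{equation}\label{eq:smooth}
\int\kappa_\eps(\rho)\,\Psi_{x,\rho}^*\tau_o\,d\rho.
\end{equation}
We have $\Psi_{0,\rho}=\rho$. So for small $U$ and all $\xi\in S_o^*M$, the map $\rho\mapsto\Psi_{x,\rho}\xi$ is a submersion onto the sphere.

Use a partition of unity and local coordinates $z=(z',z'')$ on $SO(V)$, depending smoothly on $(x,\xi)$, with $z'=\Psi_{x,\rho}\xi-\xi$ in a chart of the sphere. Then \eqref{eq:smooth} is the pairing of $\tau_o$ with a smooth kernel. The kernel is the integral over $z''$ of $\kappa_\eps(\rho(x,\xi,z))$ times a fixed smooth matrix. This proves smoothness.

Away from $\rho=1$ all derivatives of $\kappa_\eps$ are bounded. Since $\Psi_{x,1}=\mathrm{id}$, near $\rho=1$ we can arrange that $\rho(x,\xi,0)=1$ for all $x$ and $\xi$. Then every pure $x$-derivative of $\rho$ is $O(|z|)$. The chain rule and \eqref{eq:heat} give
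\[
|\partial_x^\gamma\partial_{\xi,z}^{\gamma'}\,\kappa_\eps(\rho(x,\xi,z))|\le C_{\gamma,\gamma'}\,\eps^{-(d+|\gamma'|)/2}.
\]
Thus $b=(d+k+k_0)/2$ will do.
\end{proof}

\subsection{The kinematic formula}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Absolute convergence is contained in Proposition \ref{prop:holder}. Put $\phi'=\vartheta^{-1}\phi$ and define $G$-invariant generalized valuations by
\[
\mu_A(\theta)=\int_G(\phi'\cdot g^*\theta)(A)\,dg,\qquad\mu_B(\theta)=\int_G(\psi\cdot g^*\theta)(B)\,dg.
\]
Let $\nu_\eps=R_\eps\mu_B$ and $u_\eps=T^{-1}\nu_\eps\in C^\infty(U,\Val)$. We compare the smooth functions
\begin{align*}
W_\eps(x)&=\bigl(\phi'\cdot J_x(u_\eps(x))\bigr)(A),\\
W(x)&=\int_G(\phi'\cdot J_x\chi\cdot g_*\psi)(A\cap gB)\,dg.
\end{align*}
The left side of \eqref{eq:main} is $W(0)$.

\emph{Step 1: $W_\eps(0)$ is the damped series.} Let $e\in\Val$ and let $f\in C_c^\infty(U)$ be radial. Then $R_\eps T(fe)=T(fR_\eps e)$, so \eqref{eq:int} and \eqref{eq:av} give
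\[
\int f(x)\langle u_\eps(x),e\rangle\,dx=\int f(x)\,(\psi\cdot J_xR_\eps e)(B)\,dx.
\]
Hence $\langle u_\eps(0),e\rangle=(\psi\cdot JR_\eps e)(B)$. By \eqref{eq:props} and nondegeneracy, $u_\eps(0)\in\Val^H$. The Fourier series of a smooth vector converges, so
\[
u_\eps(0)=\sum_i\exp(-\eps c_i)\,(\psi\cdot Je^i)(B)\,e_i
\]
in $\Val$. Since $\phi'\cdot Je=\phi\cdot Ie$, we obtain
\[
W_\eps(0)=\sum_i\exp(-\eps c_i)\,(\phi\cdot Ie_i)(A)\,(\psi\cdot Je^i)(B).
\]
It remains to prove that $W_\eps(0)\to W(0)$.

\emph{Step 2: weak convergence, with a rate.} Let $f$ be smooth and supported in $\frac12U$. By \eqref{eq:av},
\begin{equation}\label{eq:weak}
\int fW_\eps\,dx=\mu_A\bigl(T(fu_\eps)\bigr)=\mu_A(Tf\cdot\nu_\eps).
\end{equation}
Locally in $\rho$, extend the rotations of $U$ to a smooth family of diffeomorphisms of $M$. If $U$ is small, the lifts of the Killing fields and of the rotation fields span the tangent spaces of $S^*U$. So (V4) applies to the family $\rho g_2$. It shows that \eqref{eq:weak} equals $\int\kappa_\eps(\rho)Q_f(\rho)\,d\rho$, where
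\[
Q_f(\rho)=\int_G\int_G\bigl(Tf\cdot g_{1*}\phi'\cdot(\rho g_2)_*\psi\bigr)(g_1A\cap\rho g_2B)\,dg_2\,dg_1.
\]
Here $g_1$ ranges over a compact set. Apply Proposition \ref{prop:holder} with $\Psi_q=\rho^{-1}g_1$. It justifies changing the order of integration, and it gives an integer $l$ such that
\[
|Q_f(\rho)-Q_f(1)|\le C\|f\|_{C^l}\operatorname{dist}(\rho,1)^a.
\]
The substitution $g_2=g_1g$ and \eqref{eq:av} show that $Q_f(1)=\int fW\,dx$. By \eqref{eq:heat},
\begin{equation}\label{eq:rate}
\Bigl|\int f\,(W_\eps-W)\,dx\Bigr|\le C\eps^{a/2}\|f\|_{C^l}.
\end{equation}

\emph{Step 3: derivatives.} By invariance there is a fixed distribution $m$ on the values of forms over $o$ such that
\[
\mu_A(\Glob\Omega)=\int_Um\bigl(\widetilde\Omega(x)\bigr)\,j(x)\,dx
\]
for $\Omega$ with compact support over $U$. Here $j\,dx$ is the Riemannian volume. With $\Omega_\beta=S^\beta\cdot\Omega_0/\beta!$ we have $Tf\cdot\nu_\eps=\Glob\sum_\beta\partial^\beta f\ \nu_\eps\cdot\Omega_\beta$. So \eqref{eq:weak} gives
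\[
W_\eps(x)=\sum_{|\beta|\le n}(-\partial)^\beta\Bigl[j(x)\,m\bigl(\widetilde\nu_\eps(x)\cdot\widetilde\Omega_\beta(x)\bigr)\Bigr].
\]
By (V2), the bilinear form $m(\nu\cdot\Omega)$ is bounded by the product of the $C^k(S^*_oM)$ norms for one fixed $k$. Lemma \ref{lem:smooth} therefore gives a single $b$ such that
\begin{equation}\label{eq:deriv}
\|W_\eps\|_{C^r(\frac12U)}\le C_r\,\eps^{-b}\qquad\text{for all }r.
\end{equation}

\emph{Step 4: interpolation.} Choose $f_0\in C_c^\infty(V)$ with integral $1$ and with vanishing moments of orders $1,\dots,r-1$. Put $f(x)=\delta^{-n}f_0(x/\delta)$ for small $\delta>0$. Taylor's formula, \eqref{eq:rate} and \eqref{eq:deriv} give
\[
|W_\eps(0)-W(0)|\le C_r\bigl(\eps^{a/2}\delta^{-n-l}+\eps^{-b}\delta^r\bigr).
\]
Let $\delta^{n+l}=\eps^{a/4}$ and fix $r>4b(n+l)/a$. Then both terms tend to zero with $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
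For the first formula take $\phi=Je$ and $\psi=\chi$. If $\Delta=1$, then $\vartheta$ is invariant by \eqref{eq:props} and $\vartheta-\chi$ is nilpotent. So we may take $\phi=\vartheta^{1/2}$ and $\psi=\vartheta^{-1/2}$.
\end{proof}

\section{Kinematic formulas for the complex projective group}\label{sec:proj}

In this section $n$ is the complex dimension, and $t,s,\mu_{kq},\beta_{kq},\theta_j$ have the meaning given in \cite{bfs}. Let $\bar\eta_{pq}\in\Val^{U(n)}$ be defined like $\eta_{pq}$, with $\mu_{m,0}$ in place of $\mu^1_{m,0}$. We take two facts from \cite[Proposition 3.13]{bfs}. First, $\eta_{pq}=F_1\bar\eta_{pq}$. Second, for $p\ge q$,
\begin{equation}\label{eq:tri}
\bar\eta_{pq}\in c\,\mu_{p+q,q}+\spann\{\mu_{p+q,j}:j<q\},\qquad c>0.
\end{equation}

\subsection{The diagonal form}
As suggested by Fu's presentation of $\Val^{U(n)}$ \cite{fu06}, write $t=z_1+z_2$ and $s=z_1z_2$. Then \cite[Proposition 3.15]{bfs} gives
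\[
\bar\eta_{pq}=\tfrac12(z_1^pz_2^q+z_1^qz_2^p).
\]
We have $t^{2i}s^{n-i}=\binom{2i}i\vol/\omega_{2n}$ \cite[proof of Proposition 3.18]{bfs}. So $\omega_{2n}\langle e,e'\rangle$ is the coefficient of $z_1^nz_2^n$ in $ee'$. It follows that the $\bar\eta_{pq}$ with $q\le p\le n$ form a basis, and that those with $p>n$ vanish. Since $k_0(\chi)$ is the inverse of the pairing,
\[
k_0(\chi)=\omega_{2n}\sum_{p,q=0}^n\bar\eta_{n-p,n-q}\otimes\bar\eta_{pq}.
\]
The volume of $\CP^n$ is $\omega_{2n}$. Hence \eqref{eq:bfs} and \cite[Proposition 2.15]{bfs} give Theorem \ref{thm:proj} for $a=1$.

Apply this case to $ag_2B$ and integrate over $g_2$. It remains to prove that
\begin{equation}\label{eq:eigen}
\HH_a\eta_{pq}=\varphi_{pq}(a)\,\eta_{pq},\qquad\text{where }\HH_a=\int_{U(n+1)}(ag)^*\,dg.
\end{equation}

\subsection{The flat case}
For $b\in GL_n(\C)$ let $\HH'_b=\int_{U(n)}(bu)^*\,du$, acting on $\Val^{U(n)}$. Let $d_1(b),\dots,d_n(b)$ be the ratios of successive leading principal minors of $b^*b$.

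\begin{lemma}\label{lem:flat}
Let $m=p-q>0$. Then $\bar\eta_{pq}$ is an eigenvector of $\HH_b'$ with eigenvalue
\[
\int_{U(n)}\bigl(d_1\cdots d_p\,d_{q+1}^{-m/2}\bigr)(bu)\,du.
\]
\end{lemma}

\begin{proof}
Put $k=p+q$. If a $k$-plane has K\"ahler angles $\psi_i$, the Klain function of $\mu_{kj}$ on it is the coefficient of $y^j$ in $\prod_i(\sin^2\psi_i+y\cos^2\psi_i)$ \cite{befu}. By \eqref{eq:tri}, $\spann\{\bar\eta_{k-j,j}:j\le q\}$ therefore consists of the valuations of degree $k$ whose Klain functions vanish on all planes containing a complex $(q+1)$-plane. So this span is stable under $\HH'_b$.

Next, $\spann\{\bar\eta_{k-j,j}:j\ge q\}$ is the annihilator of the valuations of degree $2n-k$ that vanish on complex $(n-q)$-planes. The adjoint of $\HH_b'$ is $|\det b|^2\HH'_{b^{-1}}$, so this span is stable too. The two spans meet in the line through $\bar\eta_{pq}$.

To find the eigenvalue, let $K$ be the unit cube in $\C^q\oplus\R^m\subset\C^p$. Let $h$ be the Schur complement of the leading $q\times q$ block in the leading $p\times p$ block of $b^*b$. Then $bK$ has volume $d_1\cdots d_q(\det\re h)^{1/2}$. On its plane the Klain function of $\mu_{kq}$ is $\det h/\det\re h$, and those of $\mu_{kj}$, $j<q$, vanish. Hence
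\[
\bar\eta_{pq}(bK)=d_1\cdots d_p\,(\det\re h)^{-1/2}\,\bar\eta_{pq}(K).
\]
Now $(\det\re h)^{-1/2}$ is the mean of $(v^*hv)^{-m/2}$ over real unit vectors $v$. Its average over $U(m)$ is therefore that of $h_{11}^{-m/2}=d_{q+1}^{-m/2}$. Since $U(m)$ fixes $d_1\cdots d_p$, the lemma follows.
\end{proof}

\subsection{The projective case}
The next lemma shows that the valuations $\mu^1_{kq}$ of \cite{bfs} have a projective meaning.

\begin{lemma}\label{lem:beta}
The space $\mathcal B_k=\spann\{\mu^1_{kq}:2q<k\}$ is stable under $\HH_a$.
\end{lemma}

\begin{proof}
Besides $\pi$, the cosphere bundle has a second projectively equivariant fibration $\pi'$. It sends $\xi$ to the projective hyperplane through $\pi\xi$ whose tangent space lies in $\ker\xi$.

The Levi-Civita connection splits the contact hyperplane at $\xi$ as $\R v\oplus\R v'\oplus D\oplus D'$. Here $v,v'$ are the horizontal and vertical lifts of $\sqrt{-1}\,\xi$, and $D,D'$ are those of $(\C\xi)^\perp$. The form $\beta$ of \cite{bfs} is dual to $v$, up to sign. Hyperplanes are totally geodesic, so
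\[
\ker d\pi=\R v'\oplus D',\qquad\ker d\pi'=\R v'\oplus D.
\]
Their annihilators $\R\beta\oplus D^*$ and $\R\beta\oplus D'^*$ are thus projectively invariant, and so is their intersection $\R\beta$. Hence the space of forms whose restriction to the contact hyperplanes lies in
\[
\beta\wedge\Lambda^{k-1}D^*\wedge\Lambda^{2n-k-1}D'^*
\]
is projectively invariant.

On the contact hyperplane, $\theta_2$, $\theta_1$ and $\theta_0$ lie in $\Lambda^2D^*$, $D^*\wedge D'^*$ and $\Lambda^2D'^*$ respectively. By the list of invariant forms in \cite[Section 3.1]{bfs}, the unitarily invariant members of our space are, modulo $\alpha$ and $d\alpha$, the combinations of the $\beta_{kq}$. These forms define the $\mu^1_{kq}$ with $2q<k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
We prove \eqref{eq:eigen}. The valuation $s^j$ is the mean Euler characteristic of sections by projective subspaces of codimension $j$. Since $a$ permutes these subspaces, $\HH_as^j=s^j$. As $\eta_{pp}=s^p-s^{p+1}$ and $\varphi_{pp}=1$, this settles the case $p=q$.

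Let $m=p-q>0$ and $k=p+q$. By \eqref{eq:tri}, $\eta_{pq}\in\mathcal B_k$. An element of $\mathcal B_k$ is determined by its component of weight $k$ at $o=[1:0:\dots:0]$. For $\HH_a\eta_{pq}$ this component is $\int\HH'_{b(g)}\bar\eta_{pq}\,dg$, where $b(g)$ is the derivative of $ag$ at $o$ in unitary frames.

Let $d_0,\dots,d_n$ be the ratios of leading minors of $(ag)^*ag$. The ratios for $b(g)$ are then $d_1/d_0,\dots,d_n/d_0$. By the two lemmas, $\eta_{pq}$ is an eigenvector with eigenvalue
\[
\int_{U(n+1)}d_0^{-k/2}\,d_1\cdots d_p\,d_{q+1}^{-m/2}\,dg.
\]
The formula of Gelfand and Naimark \cite{gn} says that $\int\prod_id_i^{\,l_i-n+i}\,dg$ is the right side of \eqref{eq:phi}, for any exponents $l_i$. In our case
\[
l_0=l_{q+1}=n-\tfrac k2,\qquad l_i=n-i+1\ \ (1\le i\le p,\ i\ne q+1),\qquad l_i=n-i\ \ (i>p).
\]
This is a permutation of the list that defines $\varphi_{pq}$.
\end{proof}

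\section{Concluding remarks and questions}\label{sec:remarks}

\subsection{Finite formulas}
The series in Theorem \ref{thm:main} cannot be replaced by a finite sum of any kind.

\begin{proposition}
Suppose that $\int_G\chi(A\cap gB)\,dg=\sum_{i=1}^Na_i(A)b_i(B)$ for some functions $a_i,b_i$ on $\PP(M)$. Then $(M,G)$ is isotropic.
\end{proposition}

\begin{proof}
Let $A$ be a small hypersurface through $o$ with unit normal $u$, and $B$ a short curve through $o$ with unit tangent $v$. Divide the integral by their volumes and shrink both to $o$. By the Poincar\'e formula \cite{brothers,howard} the limit is $\int_H|u\cdot hv|\,dh$. So this kernel has rank at most $N$.

The cosine transform is injective on even functions \cite{groemer}. Hence the even $H$-invariant continuous functions on the unit sphere form a space of finite dimension, and $H$ has finitely many orbits on the sphere. The orbits are closed and the sphere is connected, so there is only one.
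\end{proof}

\subsection{Summation and regularity}
Let $M=G=\R^n$. If $A$ is a unit cube in $u^\perp$ and $B$ a unit segment in direction $v$, the series in Corollary \ref{cor:main} is the expansion of $|u\cdot v|$ in spherical harmonics. For even $m$ the multiplier of the cosine transform has order $m^{-(n+2)/2}$, and the harmonics of degree $m$ have dimension of order $m^{n-2}$ \cite{groemer}. At $u=v$ the terms thus have order $m^{n/2-3}$. So the undamped series diverges for $n\ge6$.

Now let $n\ge4$, and choose $r_j>0$ with $\sum r_j^{n-1}<\infty$ and $\sum r_j^{n-3/2}=\infty$. Place disjoint similar radial bumps, of radius $r_j$ and height $r_j^{n-3/2}$, on a flat part of the boundary of a smooth convex body. The resulting domain $A$ has $C^{n-2}$ boundary, and hence positive reach. Let $B$ be a large cube with a face parallel to the flat part. When this face cuts the bumps at height $y>0$, the Euler characteristic of the intersection is the number of bumps of height at least $y$. Hence $\int|\chi(A\cap(B+x))|\,dx=\infty$. By contrast, in isotropic spaces the kinematic formulas hold for a class much larger than the sets of positive reach \cite{fpr}.

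\subsection{Questions}
For a given pair $(M,G)$, what is the least order of differentiability for which Theorem \ref{thm:main} holds? It should depend on the orbit structure of $H$ on the unit sphere.

Formula \eqref{eq:J} is finite, but we have not reduced it to a closed expression in the curvature. For hermitian symmetric spaces, Section \ref{sec:proj} suggests looking for a version of $F$ whose values are eigenvectors for the averages of holomorphic automorphisms. Does such a version exist?

\end{document}
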